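\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\BV}{\mathbb V}\newcommand{\BX}{\mathbb X}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BP}{\mathbb P}\newcommand{\BL}{\mathbb L}
\newcommand{\CN}{\mathcal N}\newcommand{\CM}{\mathcal M}\newcommand{\CE}{\mathcal E}
\newcommand{\CZ}{\mathcal Z}\newcommand{\CY}{\mathcal Y}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CL}{\mathcal L}\newcommand{\CF}{\mathcal F}
\newcommand{\CC}{\mathcal C}\newcommand{\sW}{\mathsf W}\newcommand{\sK}{\mathsf K}
\newcommand{\bO}{\breve O}\newcommand{\wh}{\widehat}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Orb}{Orb}\DeclareMathOperator{\Int}{Int}\DeclareMathOperator{\val}{val}
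\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Spf}{Spf}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmetic transfers by a local method]{Maximal parahoric arithmetic transfers\\ by a local method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F_0$ be an unramified quadratic extension of $p$-adic fields, with $p$ odd. We give a purely local proof of Z.~Zhang's arithmetic transfer identities at all maximal parahoric levels and for every $F_0$. The arithmetic fundamental lemma is included. The main step is to compute the Fourier transform of the intersection number of Kudla--Rapoport divisors with any vertical curve, and with any horizontal curve having complex multiplication. It follows that intersection numbers and derived orbital integrals satisfy the same functional equation.
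\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The arithmetic Gan--Gross--Prasad conjecture extends the Gross--Zagier formula to higher dimension. W.~Zhang's relative trace formula \cite{WZ12} approaches it through local identities between derivatives of orbital integrals and intersection numbers on Rapoport--Zink spaces. At inert places the following identities are known.
\begin{itemize}
\item The \emph{arithmetic fundamental lemma} (AFL) at hyperspecial level. It was proved by W.~Zhang \cite{WZ21} over $\BQ_p$ for $p\ge n$, by Mihatsch--Zhang \cite{MZ} for $q\ge n$, and by Z.~Zhang \cite{ZZ} for all odd $p$.
\item The \emph{arithmetic transfer} (AT) identities at maximal parahoric levels. Z.~Zhang \cite{ZZ} formulated them, extending \cite{RSZ}, and proved them for $F_0/\BQ_p$ unramified. Luo--Mihatsch--Zhang \cite{LMZ} removed this assumption and simplified part of the proof.
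\end{itemize}
All these proofs are global. They place the local numbers in Fourier coefficients of modular forms built from Shimura varieties. The goal of this paper is a short proof that stays on the Rapoport--Zink space.

\subsection{The arithmetic transfer identities}

Let $p$ be odd, and let $F/F_0$ be an unramified quadratic extension of $p$-adic fields. Write $O=O_F$. Let $\varpi$ be a uniformizer of $F_0$ and $q$ its residue cardinality. Let $L$ be a vertex lattice of rank $n$ and type $t$: thus $L\subseteq L^\vee\subseteq\varpi^{-1}L$, and $L^\vee/L$ has length $t$.

\subsubsection{Geometric side}
Let $\CN=\CN_n^{[t]}$ be the Rapoport--Zink space over $\bO=O_{\breve F}$ of formal modules $X$ of signature $(1,n-1)$, equipped with a polarization $\lambda$ whose kernel lies in $X[\varpi]$ and has order $q^{2t}$, and with a framing to a fixed supersingular $\BX$. Let $\CE$ be the principally polarized module of signature $(0,1)$ over $\bO$. The hermitian space $\BV=\Hom^\circ_O(\CE,\BX)$ has dimension $n$ and is not isometric to $L\otimes\BQ$. For $0\ne u\in\BV$, the Kudla--Rapoport divisors $\CZ(u)$ and $\CY(u)$ are the loci where $u:\CE\to X$ and $\lambda u:\CE\to X^\vee$, respectively, are homomorphisms.

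Let $\CR\to\CN\times\CN$ be the resolution of \cite{ZZ}, recalled in \S\ref{ss:res}. The diagonal $\Delta$ and the graph $\Gamma_g$ of $g\in\U(\BV)$ lift to $\CR$. For regular semisimple $(g,u)$ put
\[
\Int^\CZ(g,u)=\chi\bigl(\CN,\ \CO_{\CZ(u)}\otimes^\BL(\CO_{\Gamma_g}\otimes^\BL_\CR\CO_\Delta)\bigr),
\]
and define $\Int^\CY(g,u)$ in the same way. An orthogonal decomposition $L=L^\flat\oplus Oe$, with $i=\val(e,e)\in\{0,1\}$, gives a vector $e\in\BV$ of the same norm. It also identifies the space attached to $L^\flat$ with $\CZ(e)$ if $i=0$, and with $\CY(\varpi^{-1}e)$ if $i=1$. Accordingly $\Int(g)$ denotes $\Int^\CZ(g,e)$ or $\Int^\CY(g,\varpi^{-1}e)$.

\subsubsection{Analytic side}
An orthogonal basis of $L$ defines rational structures $L_0\subseteq L_0^\vee\subset V_0$ and the symmetric space $S=\{\gamma:\gamma\bar\gamma=1\}$. Let $S(L,L^\vee)$ be the set of $\gamma\in S$ preserving $L$ and $L^\vee$. On $S\times V_0\times V_0^*$ consider
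\[
f=1_{S(L,L^\vee)}\otimes1_{L_0}\otimes1_{(L_0^\vee)^*},\qquad f'=1_{S(L,L^\vee)}\otimes1_{L_0^\vee}\otimes1_{L_0^*}.
\]
With $\eta=(-1)^{\val}$, the orbital integral is
\[
\Orb((\gamma,u_1,u_2),f,s)=\eta\bigl(\det(\gamma^ju_1)_{j=0}^{n-1}\bigr)\int_{\GL(V_0)}f(h^{-1}\gamma h,h^{-1}u_1,u_2h)\,\eta(\det h)|\det h|^s\,dh .
\]
The group version $\Orb(\gamma,1_{S(L,L^\vee)},s)$ is the analogous integral over $\GL(V_0^\flat)$, with transfer factor $\eta(\det(\gamma^je))$. In both cases the stabilizer of the lattice chain has volume $1$. We write $\partial\!\Orb$ for the derivative at $s=0$.

The triple $(\gamma,u_1,u_2)$ \emph{matches} $(g,u)$ if an $F$-linear isomorphism carries it to $(g,u,(\cdot,u))$. The element $\gamma$ matches $g$ if they are conjugate by an $F$-linear isomorphism respecting $e$ and $e^\perp$.

\begin{theorem}\label{main}
Let $p$ be odd, $F_0$ arbitrary and $0\le t\le n$. For matching regular semisimple elements,
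\begin{align*}
\partial\!\Orb((\gamma,u_1,u_2),f)&=-\Int^\CZ(g,u)\log q,\\
\partial\!\Orb((\gamma,u_1,u_2),f')&=-(-1)^t\Int^\CY(g,u)\log q,\\
\partial\!\Orb(\gamma,1_{S(L,L^\vee)})&=-(-1)^{i(n-t)}\Int(g)\log q.
\end{align*}
\end{theorem}

This is the arithmetic transfer theorem of \cite{ZZ}, without its assumption on $F_0$. The case $t=0$ is the AFL.

\begin{remark}
The sign $(-1)^{i(n-t)}$ is not displayed in \cite{ZZ}. There the case $i=1$ is treated by passing to the pair $(L^\vee,e/(e,e))$, whose transfer factor absorbs it. With the transfer factor of $(L,e)$ the sign is needed. For example, let $n=2$ and $t=i=1$, and let $\gamma$ have upper and lower off-diagonal entries of valuations $2$ and $0$. Then the orbital integral is $1-q^{-s}$, whose derivative is positive.
\end{remark}

\subsection{Local modularity on vertical and horizontal curves}

Fix $g$ with distinct eigenvalues. Its derived fixed locus is a $1$-cycle, so we study the functions $u\mapsto\CZ(u)\cdot\CC$ and $u\mapsto\CY(u)\cdot\CC$ for a single curve $\CC$. We prove
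\[
\CY(\cdot)\cdot\CC+q^t\,\bigl(\CZ(\cdot)\cdot\CC\bigr)^{\wedge}=
\begin{cases}0&\text{if $\CC$ is vertical},\\ \text{an explicit integral}&\text{if $\CC$ is a horizontal CM curve}.\end{cases}
\]
The first line (Theorem \ref{vertical}) is the local modularity conjecture of \cite{ZZ}. It becomes easy once the polarization is forgotten, because the reduced locus is then stratified by open subsets of affine spaces.

The second line (Theorem \ref{horizontal}) is the main new point. The extensions of $X$ by $\CE$ contain a closed unit disc, and the intersection multiplicity is the valuation of its coordinate. Weierstrass preparation on this disc expresses the multiplicity as an integral over the Tate module.

Summed over the horizontal fixed curves, these integrals give exactly the extra term that appears when the functional equation of orbital integrals is differentiated. The difference of the two sides of Theorem \ref{main} therefore satisfies a homogeneous equation, and an uncertainty principle shows that it vanishes.

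\subsection{Relation to earlier work}

The induction through an $\SL_2$-symmetry is due to W.~Zhang \cite{WZ21}. Its local form is Beuzart-Plessis's proof of the Jacquet--Rallis fundamental lemma \cite{BP}. Splitting a cycle into vertical and horizontal parts and taking Fourier transforms is the method of Li--Zhang \cite{LZ} for the Kudla--Rapoport conjecture. They proved vertical modularity for $t=0$; see \cite{San,ZZ,CHZ} for parahoric levels.

The relative Cayley map and the simultaneous induction on $\CZ$ and $\CY$ come from \cite{ZZ}, and we reprove what we need of them in \S\ref{s:cayley}. Special cycles on the unpolarized space appear in \cite{ZZtw}. Theorem \ref{horizontal} extends the computations for quasi-canonical lifts \cite{Gross,KR} and for maximal orders \cite{How,Mih}, but does not use them. The group of extensions is modelled on Serre--Tate coordinates. The kernel in \eqref{K} is familiar from derivatives of Whittaker functions \cite{YZZ}.

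Compared with \cite{ZZ,LMZ}, we use no Shimura variety, and hence no uniformization, Green function or modularity of generating series. We also do not use smooth transfer, the fundamental lemma, the AFL for maximal orders, or local constancy of intersection numbers. The global modularity theorem of \cite{ZZ} is neither used nor reproved.

Part 1 contains the reductions and the analytic side. Part 2 proves the two cases of local modularity. Part 3 puts them together.

\subsection*{Notations and conventions}

\begin{itemize}
\item $k$ is the residue field of $\bO$, $C$ is a completed algebraic closure of $\breve F$, and $\val(\varpi)=1$. We write $r_+=\max(r,0)$.
\item $\psi$ is an additive character of $F_0$ of conductor $O_{F_0}$, and $\psi_F=\psi\circ\tr_{F/F_0}$. A hermitian space carries its self-dual measure, and $\wh\phi(y)=\int\phi(u)\psi_F((u,y))\,du$. Thus $\wh{1_T}=\vol(T)1_{T^\vee}$ for a lattice $T$.
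\item A \emph{module} is a $p$-divisible strict formal $O_{F_0}$-module with an action of $O$, and homomorphisms are $O$-linear. Its Lie algebra and Hodge filtration split as $\Lie_0\oplus\Lie_1$ and $\Fil_0\oplus\Fil_1$, where $O$ acts on the parts of index $0$ through the structure map. In signature $(1,n-1)$, both $\Lie_0$ and $\Fil_1$ are line bundles. For $\CE$ both vanish.
\end{itemize}
We use the following standard facts. Here $K/\breve F$ is a finite extension.
\begin{enumerate}
\item[(P1)] Modules over a perfect ring are classified by their relative Dieudonn\'e modules. Lifts of modules and homomorphisms along square-zero thickenings are governed by the Hodge filtration (Grothendieck--Messing theory). Rapoport--Zink spaces are locally formally of finite type, and their period maps are \'etale \cite{RZ,ACZ}.
\item[(P2)] The Tate module functor is fully faithful on $p$-divisible groups over $O_K$ \cite{Tate}. Up to isogeny its image consists of the crystalline representations with Hodge--Tate weights in $\{0,1\}$ \cite{Kisin}, and the part of weight $1$ is the Lie algebra. A crystalline representation of $\mathrm{Gal}(\bar K/K)$ with all weights $0$ is trivial.
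\item[(P3)] The duality $X\mapsto X^\vee$ comes with a functorial perfect pairing of Tate modules \cite{Fal}, \cite[Appendix]{LMZ}. So for $X$ over $O_K$, a quasi-polarization amounts to a Galois invariant hermitian form on $V(X)=T(X)\otimes\BQ$, where $T(X)=\Hom_O(T_p\CE,T_pX)$. Under it $T(X^\vee)=T(X)^\vee$.
\item[(P4)] A $p$-divisible group over $k[[s]]$ with isoclinic fibers is isogenous to a constant one \cite[2.17]{dJO}.
\end{enumerate}
From \cite{ZZ} we take only the formulation. This includes the facts, due to \cite{Gortz,Cho}, that $\CN$ has the semi-stable local model recalled in \S\ref{ss:res} and that $\CZ(u),\CY(u)$ are Cartier divisors.

\part{Reductions and orbital integrals}

\section{Reformulation via counting lattices}

\subsection{The resolution}\label{ss:res}
Let $\CL=\Hom(\Lie_0X,\Lie_0X^\vee)$. The isogenies $\lambda$ and $\varpi\lambda^{-1}$ give sections $\alpha$ of $\CL$ and $\beta$ of $\CL^{-1}$, with $\alpha\beta=\varpi$. Where both vanish, the completed local ring of $\CN$ is $\bO[[\alpha,\beta,x_1,\dots,x_{n-2}]]/(\alpha\beta-\varpi)$. Elsewhere $\CN$ is formally smooth. By definition $\CR$ is the blow-up of $\CN\times\CN$ along $\alpha_1=\alpha_2=0$. Explicitly,
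\begin{equation}\label{R}
\CR=\{\text{lines }\ell\subset\CL_1\oplus\CL_2:\ (\alpha_1,\alpha_2)\in\ell,\ (\beta_1,-\beta_2)|_\ell=0\}.
\end{equation}
Indeed, where all four sections vanish, both sides are the usual small resolution of $\alpha_1\beta_1=\alpha_2\beta_2$. Elsewhere both are $\CN\times\CN$.

Thus $\CR$ is regular of dimension $2n-1$. It is also the blow-up along $\beta_1=\beta_2=0$, since $\beta_1\beta_2(\alpha_1,\alpha_2)=\varpi(\beta_2,\beta_1)$. The lift of $\Gamma_g$ is obtained by taking for $\ell$ the graph of the isomorphism $\CL_1\cong\CL_2$ induced by $g$.

\subsection{Three functions}
A \emph{datum} of rank $n\ge0$ is a triple $x=(V,g,u)$, where $V$ is hermitian, $g\in\U(V)$, and $u,gu,\dots,g^{n-1}u$ is a basis of $V$. Given $t$, call $x$ \emph{even} if $\val\det V\equiv t\bmod2$, and \emph{odd} otherwise. Call $x$ \emph{separable} if $g$ has distinct eigenvalues.

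Let $\jmath$ be the conjugate-linear involution of $V$ with $\jmath u=u$ and $\jmath g\jmath=g^{-1}$. For a lattice $M$, let $\ell(M)\in\BZ$ be its length relative to $\bigoplus_{j<n}Og^ju$. A \emph{chain} is a pair of lattices $L_1\subseteq L_2\subseteq\varpi^{-1}L_1$, stable under $g$ and $\jmath$, with $L_2/L_1$ of length $t$. Letting $T$ run over the $g$-stable vertex lattices of type $t$, put
\begin{align*}
S_\CZ(x,s)&=\sum_{u\in L_1,\ (L_2,u)\subseteq O}(-q^s)^{\ell(L_1)},&U_\CZ(x)&=\#\{T:u\in T\},\\
S_\CY(x,s)&=\sum_{u\in L_2,\ (L_1,u)\subseteq O}(-q^s)^{\ell(L_2)},&U_\CY(x)&=\#\{T:u\in T^\vee\}.
\end{align*}
For $?\in\{\CZ,\CY\}$ let $J_?(x)=-(\log q)^{-1}\frac d{ds}S_?(x,s)|_{s=0}$. If $x$ is odd, then $U_?(x)=0$ and $V\cong\BV$, and we put $I_?(x)=\Int^?(g,u)$. If $x$ is even we put $I_?(x)=0$. All these functions are $0$ if $t>n$.

\begin{theorem}\label{main2}
For all $x$, $t$ and $?$ we have $S_?(x,0)=U_?(x)$. If $x$ is odd, then $J_?(x)=I_?(x)$.
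\end{theorem}

This implies Theorem \ref{main}. Matching carries the conjugation on $V_0\otimes F$ to $\jmath$. So the substitution $(L_1,L_2)=(hL,hL^\vee)$ turns the orbital integrals of $f$ and $f'$ into $S_\CZ$ and $(-1)^tS_\CY$, up to powers of $q^s$. These powers do not affect the derivative, since $S_?(x,0)=0$ for odd $x$.

In the group case, the pairs $(hL,hL^\vee)$ with $h\in\GL(V_0^\flat)$ are exactly those allowed by the conditions on $u$ in $S_\CZ$ for $u=e$ (if $i=0$), or in $S_\CY$ for $u=\varpi^{-1}e$ (if $i=1$). In the latter case $\ell(L_2)=\val\det(\gamma^je)-\val\det h-n+t$, which gives the sign.

\subsection{Duality}
Let $x^\vee$ be $x$ with the form multiplied by $-\varpi$. Then
\begin{equation}\label{dual}
(S_\CY,U_\CY,I_\CY)(x)\text{ in type }t\quad=\quad(S_\CZ,U_\CZ,I_\CZ)(x^\vee)\text{ in type }n-t.
\end{equation}
To see this, use $(L_1,L_2)\mapsto(L_2,\varpi^{-1}L_1)$, $T\mapsto T^\vee$ and $X\mapsto X^\vee$. The last map exchanges $\alpha$ and $\beta$, so it preserves $\CR$.

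All our functions are unchanged if $u$ is multiplied by a unit, or $g$ by a scalar $\zeta$ of norm $1$. The $\CZ$-functions vanish unless $(u,u)$ and $(gu,u)$ are integral.

\section{Reduction via the Cayley map}\label{s:cayley}

Let $x=(V,g,e)$ be a datum with $(e,e)=1$. Write $V=V^\flat\oplus Fe$ orthogonally, and $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. If $1-d\in O^\times$, put, as in \cite{ZZ},
\[
g^\flat=a+\frac{bc}{1-d},\qquad u^\flat=\frac b{1-d},\qquad c^\flat=\frac c{1-d},\qquad x^\flat=(V^\flat,g^\flat,u^\flat).
\]

\begin{proposition}\label{cayley}
The triple $x^\flat$ is a datum, and $S_\CZ,U_\CZ,I_\CZ$ take the same values at $x$ and $x^\flat$. Every datum whose vector has integral norm is of the form $x^\flat$.
\end{proposition}

\begin{proof}
For $y,y'\in V^\flat$ and $\nu,\mu\in F$,
\begin{equation}\label{rel}
g(y+\nu e)=y'+(\nu+\mu)e\iff\nu=c^\flat(y)-\frac\mu{1-d},\quad y'=g^\flat y-\mu u^\flat .
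\end{equation}
Comparing norms for all $(y,\mu)$, we find that $g$ is unitary if and only if
\begin{equation}\label{unit}
g^\flat\in\U(V^\flat),\qquad c^\flat=(g^\flat\,\cdot\,,u^\flat),\qquad\tr_{F/F_0}\frac1{1-d}=1+(u^\flat,u^\flat).
\end{equation}
Moreover
\begin{equation}\label{wedge}
e\wedge ge\wedge\dots\wedge g^{n-1}e=e\wedge b\wedge g^\flat b\wedge\dots\wedge(g^\flat)^{n-2}b .
\end{equation}
So $x^\flat$ is a datum. Every element of $O_{F_0}$ is the trace of a unit, so the construction can be reversed as claimed.

\emph{Lattices.} The left side of \eqref{rel} implies $g(\jmath y'+(\bar\nu+\bar\mu)e)=\jmath y+\bar\nu e$. Hence $\jmath y=g^\flat\jmath y'+\bar\mu u^\flat$ for all $(y,\mu)$. This says that $g^\flat\jmath g^\flat=\jmath$ and $g^\flat\jmath u^\flat=u^\flat$, so the involution of $x^\flat$ is $g^\flat\jmath$.

Every lattice occurring in $S_\CZ(x)$ or $U_\CZ(x)$ has the form $M\oplus Oe$. Such a lattice is $g$-stable if and only if $M$ is $g^\flat$-stable, $u^\flat\in M$ and $(M,u^\flat)\subseteq O$. By \eqref{wedge}, $\ell(M\oplus Oe)=\ell(M)$. This proves the claim for $S_\CZ$ and $U_\CZ$.

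\emph{Intersection numbers.} Let $x$ be odd. Over $\CZ(e)$ the homomorphism $e$ splits $X$ orthogonally as $X^\flat\times\CE$. So $\CZ(e)$ is empty if $t=n$. Otherwise $n\ge2$ and $\CZ(e)=\CN^\flat:=\CN_{n-1}^{[t]}$. Since $\Lie_0\CE=0$, formula \eqref{R} shows that the preimage of $\CN^\flat\times\CN^\flat$ in $\CR$ is the resolution $\CR^\flat$.

Let $X_1,X_2$ be points of $\CN^\flat$. By \eqref{unit}, $g$ lifts to $X_1\times\CE\to X_2\times\CE$ if and only if $g^\flat$ lifts to $X_1\to X_2$ and $u^\flat$ lifts to $\CE\to X_2$. In that case $g$ and $g^\flat$ agree on $\Lie_0$. Therefore
\[
\Gamma_g\cap\CR^\flat=\Gamma_{g^\flat}\cap\mathrm{pr}_2^{-1}\CZ(u^\flat)\quad\text{inside }\CR^\flat .
\]
This is a Cartier divisor in $\Gamma_{g^\flat}$, so it has codimension $2$ in the regular $\Gamma_g$. As $\CR^\flat$ is locally cut out by two equations, neither intersection has higher Tor. Now tensor with the diagonal of $\CR^\flat$ and take $\chi$. This gives $I_\CZ(x)=I_\CZ(x^\flat)$.
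\end{proof}

The next lemma replaces local constancy of intersection numbers.

\begin{lemma}\label{twist}
Suppose $(e,e)=1$ and $d\in O$. There is $\zeta\in F$ of norm $1$ such that $1-\zeta d\in O^\times$ and $(V,\zeta g,e)^\flat$ is separable.
\end{lemma}

\begin{proof}
The first condition holds for infinitely many $\zeta$. Let $P$ and $R$ be the characteristic polynomials of $g$ and $a$. They are coprime, because $R/P=\sum_j(g^je,e)z^{-j-1}$ and the matrix $((g^{i+j}e,e))_{0\le i,j<n}$ is invertible. The eigenvalues of $\zeta^{-1}(\zeta g)^\flat$ are the roots of
\[
\det\bigl(\diag(z,\dots,z,\zeta^{-1})-g\bigr)=(P-zR)+\zeta^{-1}R .
\]
In a pencil spanned by coprime polynomials in characteristic $0$, only finitely many members have a multiple root.
\end{proof}

\section{Functional equations on the analytic side}\label{s:an}

Fix a separable characteristic polynomial. Let $A=F[g]$, with the involution $\bar g=g^{-1}$. Let $A_0$ be the fixed algebra, and $A^1=\{h:h\bar h=1\}$. Write $\tr$ and $\Nm$ for the trace and norm of $A_0/F_0$.

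Data with this polynomial are classified by the element $\xi\in A_0^\times$ such that $(bu,u)=\tr(b\xi)$ for all $b\in A_0$. The pair $(V,g)$ corresponds to the \emph{class} of $\xi$ modulo norms from $A^\times$. We regard $S_?,J_?,U_?,I_?$ as functions of $\xi$. Note that $(u,u)=\tr\xi$.

Put $\check\Phi(b)=\int_{A_0}\Phi(\xi)\psi(\tr b\xi)\,d\xi$. Define a unitary operator $\sW$ on $L^2(A_0)$ by
\[
(\sW\Phi)\check{\ }(b)=\eta(\Nm b)\,|\Nm b|^{-1}\,\check\Phi(-b^{-1}).
\]

\begin{lemma}[Uncertainty principle]\label{unc}
Let $\Phi\in L^2(A_0)$. If $\Phi$ is supported on $\val\tr\xi\ge1$ and $\sW\Phi$ is supported on $\val\tr\xi\ge0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
The translations $\check\Phi(b)\mapsto\check\Phi(b+r)$ for $r\in F_0$, together with $\sW$, generate the usual principal series action of $\SL_2(F_0)$ by fractional linear substitutions. By assumption $\Phi$ is fixed by $\left(\begin{smallmatrix}1&\varpi^{-1}O_{F_0}\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\O_{F_0}&1\end{smallmatrix}\right)$. These generate $\SL_2(F_0)$. So $\Phi$ is supported on the null set $\tr\xi=0$.
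\end{proof}

Given $(V,g)$ and a function $\phi$ on $V$, put $\phi^\natural(\xi)=\int_{A^1}\phi(hu)\,dh$ if $\xi$ is the invariant of $(V,g,u)$, and put $\phi^\natural=0$ on the other classes. If $\phi$ has bounded support and at most polynomial growth in the valuations of the components of $\xi$, then so does $\phi^\natural$. In that case $\phi^\natural\in L^1\cap L^2$.

\begin{lemma}\label{weil}
For a Schwartz function $\phi$ on $V$ we have $(\wh\phi\,)^\natural=\eta(\det V)\,\sW\phi^\natural$. In particular $\sW$ commutes with restriction to each class.
\end{lemma}

\begin{proof}
Up to a fixed constant, $(\phi^\natural)\check{\ }(b)=\int_V\phi(u)\psi((bu,u))\,du$. The Weil index of a hermitian form for $F/F_0$ is $\eta$ of its determinant. So Weil's formula for the Fourier transform of a quadratic character \cite{Weil} reads
\[
\int_V\wh\phi(u)\psi((bu,u))\,du=\eta(\det V)\,\eta(\Nm b)\,|\Nm b|^{-1}\int_V\phi(u)\psi(-(b^{-1}u,u))\,du .
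\]
This is the first claim. The second follows because the $\phi^\natural$ are dense in $L^2$ of the class.
\end{proof}

Write $A_0=\prod_iA_{0,i}$ as a product of fields, of residue degrees $f_i$ over $F_0$. Let $d^\times z$ be the Haar measure on $A_{0,i}^\times$ giving the units volume $1$. For odd $\xi$ put
\begin{equation}\label{K}
\sK(\xi)=\sum_if_i\int_{A_{0,i}}U_\CY(\xi+z)\,d^\times z .
\end{equation}
The integrand vanishes near $z=0$, since the set of odd $\xi$ is open.

\begin{proposition}\label{analytic}
The functions $S_?(\cdot,0)$, $J_?$ and $U_?$ are locally constant on $A_0^\times$ and lie in $L^1\cap L^2$. Moreover:
\begin{enumerate}
\item $U_\CY=(-q)^t\sW U_\CZ$ and $S_\CY(\cdot,0)=(-q)^t\sW S_\CZ(\cdot,0)$.
\item If $S_\CY(\cdot,0)=U_\CY$, then $J_\CY=(-q)^t\sW J_\CZ+\sK$ on the odd classes.
\end{enumerate}
\end{proposition}

\begin{proof}
The $g$-stable lattices in $V$ are finite in number modulo $A^\times$. Hence the $g$-stable vertex lattices are finite in number modulo $A^1$. So on an even class $U_\CZ=\sum c_T1_T^\natural$ and $U_\CY=\sum c_T1_{T^\vee}^\natural$, where the sums are finite. Since $\wh{1_T}=q^{-t}1_{T^\vee}$, Lemma \ref{weil} gives the claims on $U_?$.

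Identify $V$ with $A$ through $u$, and a $\jmath$-stable lattice with its fixed part in $A_0$. Let $*$ denote the dual for the trace form. Then
\[
S_\CZ=\sum_{1\in L_1}(-q^s)^{\ell(L_1)}1_{L_2^*},\qquad S_\CY=\sum_{1\in L_2}(-q^s)^{\ell(L_2)}1_{L_1^*}.
\]
These sums are locally finite on $A_0^\times$. Chains are finite in number modulo $A_0^\times$, so the sums converge geometrically in $L^1\cap L^2$ for $|\mathrm{Re}\,s|<\frac12$. Their transforms are
\[
\check S_\CZ(b)=\sum_{1\in L_1,\ b\in L_2}(-q^s)^{\ell(L_1)}\vol(L_2^*),\qquad
\check S_\CY(b)=\sum_{1\in L_2,\ b\in L_1}(-q^s)^{\ell(L_2)}\vol(L_1^*).
\]
Replacing $L_j$ by $bL_j$ in the second sum gives
\[
\check S_\CY(b)=(-q^{1+s})^t\,|\Nm b|^s\,(\sW S_\CZ)\check{\ }(b).
\]
At $s=0$ this proves (1). Differentiating gives
\[
J_\CY=(-q)^t\sW J_\CZ+(\mathsf M-t)S_\CY(\cdot,0),
\]
where $\mathsf M$ multiplies $\check\Phi$ by $\val\Nm b=\sum_if_i\ord(b_i)$.

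By scaling, $\ord(b_i)$ differs by a constant from $\int(\psi(\tr b_iz)-1_{|z|\le1})\,d^\times z$, taken over a large ball. So if $\Phi$ is a test function supported on the odd classes, then $\mathsf M\Phi(\xi)=\sum_if_i\int\Phi(\xi+z)\,d^\times z$ for even $\xi$. Therefore $\int(\mathsf MU_\CY)\Phi=\int U_\CY(\mathsf M\Phi)=\int\sK\Phi$. This proves (2).
\end{proof}

\part{Local modularity}

\section{Vertical curves}

\subsection{Forgetting the polarization}
Let $\BX$ be a module over $k$ isogenous to $\CE^n$. Let $\CM$ be the Rapoport--Zink space of \emph{unpolarized} modules of signature $(1,n-1)$ with a framing to $\BX$ of any height. It is formally smooth over $\bO$. The spaces $\BV=\Hom^\circ(\CE,\BX)$ and $\BV^*=\Hom^\circ(\BX,\CE)$ are dual. For nonzero $u\in\BV$ and $y\in\BV^*$, let $\CZ(u)$ and $\CZ^*(y)$ be the loci where they are homomorphisms.

A polarization identifies $u\in\BV$ with $u^*=(\cdot,u)\in\BV^*$. Under $\CN\to\CM$, the loci $\CZ(u)$ and $\CZ^*(u^*)$ pull back to $\CZ(u)$ and $\CY(u)$.

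\begin{lemma}\label{normal}
$\CZ(u)$ and $\CZ^*(y)$ are Cartier divisors on $\CM$, with normal bundles $\Lie_0$ and $\Fil_1^{-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal I$ be the ideal of $\CZ(u)$. Modulo $\mathcal I^2$, the obstruction to lifting $u$ is a map $\Fil_0\CE\to\Lie_0X\otimes\mathcal I/\mathcal I^2$, whose vanishing locus is $\CZ(u)$. So $\Lie_0^{-1}$ surjects onto $\mathcal I/\mathcal I^2$, and $\mathcal I$ is locally principal. A local generator is nonzero, because on the generic fiber $\CZ(u)$ imposes a proper linear condition on the period. For $y$, the obstruction is a map $\Fil_1X\to\Lie_1\CE\otimes\mathcal I/\mathcal I^2$, and the argument is the same.
\end{proof}

Let $M_0\oplus M_1$ be the covariant Dieudonn\'e module of $X\in\CM(k)$, with Verschiebung $\mathsf V$. Put $D=\mathsf VM_1$, $D^+=M_0$ and $\tau=\varpi\mathsf V^{-2}$. Then $M_0\otimes\BQ=\BV\otimes_F\breve F$, and $\tau$ is the Frobenius of $\breve F/F$. In this way $\CM(k)$ is the set of pairs of lattices such that $D$ and $\tau D$ both have colength $1$ in $D^+$. Over a perfect base,
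\begin{equation}\label{bundles}
\Lie_0=D^+/D,\qquad\Fil_1^{\otimes q}\cong D^+/\tau D .
\end{equation}
Let $\Lambda=\BV\cap D$, and let $\Lambda^\sharp\subset\BV$ be the smallest lattice whose $\bO$-span contains $D^+$. Then
\[
\Hom(\CE,X)=\Lambda,\qquad\Hom(X,\CE)=(\Lambda^\sharp)^* .
\]
Let $\vol_X$ be the Haar measure on $\BV$ in which a lattice $\Lambda'$ has volume $\deg(\Lambda'\otimes\CE\to X)^{-1}$. It is locally constant in $X$. If $X$ has a quasi-polarization $\lambda$, the composite $\Lambda'\otimes\CE\to X\to X^\vee\to\Lambda'^\vee\otimes\CE$ shows that
\begin{equation}\label{volX}
\vol_X=(\deg\lambda)^{1/2}\vol .
\end{equation}

The following is the familiar chain argument of \cite{Vol}.

\begin{lemma}\label{points}
We have $\Lambda\subsetneq\Lambda^\sharp\subseteq\varpi^{-1}\Lambda$. The space $(\Lambda^\sharp/\Lambda)\otimes k$ has a basis $z,\tau z,\dots,\tau^{m-1}z$ such that, for some $0\le a<m$, the images of $D$ and $D^+$ are spanned by the first $a$ and $a+1$ vectors. Moreover $\vol_X(\Lambda)=q^{-2a-1}$.
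\end{lemma}

\begin{proof}
Consider the lattices
\[
\cdots\subseteq D\cap\tau^{-1}D\cap\tau^{-2}D\subseteq D\cap\tau^{-1}D\subseteq D\subset D^+\subseteq D^++\tau D^+\subseteq\cdots.
\]
Each step has length at most $1$. On either side the sequence stops at its first $\tau$-stable term. Such a term exists, since a power of $\tau$ fixes $D$ and $D^+$.

We obtain $\Lambda\otimes\bO=D_0\subset\dots\subset D_m=\Lambda^\sharp\otimes\bO$, with steps of length $1$ and $D_{j+1}=D_j+\tau D_j$ for $0<j<m$. Take for $z$ a generator of $D_1/D_0$. Finally, the Dieudonn\'e module of $\Lambda\otimes\CE$ has colength $a+1$ in $M_0$ and $a$ in $M_1$.
\end{proof}

\subsection{Reduction to lines}

\begin{theorem}\label{vertical}
Let $\CC\subset\CM_{\rm red}$ be an integral proper curve. Then $\CZ(u)\cdot\CC$ and $\CZ^*(y)\cdot\CC$ extend to Schwartz functions, and for $X\in\CC(k)$,
\[
\CZ^*(y)\cdot\CC+\int_\BV(\CZ(u)\cdot\CC)\,\psi_F(y(u))\,d\!\vol_X(u)=0 .
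\]
In particular $\CY(\cdot)\cdot\CC+q^t(\CZ(\cdot)\cdot\CC)^\wedge=0$ for every proper curve $\CC\subset\CN_{\rm red}$.
\end{theorem}

\begin{proof}
Given $\Lambda,\Lambda^\sharp,m,a$ as in Lemma \ref{points}, let $B=B(\Lambda,\Lambda^\sharp,a)$ be the projective variety of all pairs $(D,D^+)$ lying between $\Lambda\otimes\bO$ and $\Lambda^\sharp\otimes\bO$, with $D$ of length $a$ over the former. By (P1) its perfection maps to $\CM$. So a line bundle on $\CM$ gives a class in $\mathrm{Pic}(B)[1/p]$, and has a degree on $\mathrm{CH}_1(B)_\BQ$. Only finitely many triples $(\Lambda,\Lambda^\sharp,a)$ occur along $\CC$. So it suffices to treat curves in $B$, and we induct on $m$.

Let $B^\circ\subseteq B$ be the complement of the varieties of the same kind with smaller $m$. By Lemma \ref{points}, $(D,D^+)\mapsto kz$ identifies the perfection of $B^\circ$ with that of the complement of the rational hyperplanes in $\BP^{m-1}$. This complement is open in $\mathbb A^{m-1}$, so $\mathrm{CH}_1(B^\circ)_\BQ=0$ for $m\ge3$. In that case every curve is rationally equivalent to a cycle in $B\smallsetminus B^\circ$, and induction applies.

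If $m=1$, then $B$ is a point. So let $m=2$ and $\CC=B=\BP^1$. In computing the degrees below we may assume $n\ge3$, after replacing $X$ by $X\times\CE$.

Suppose $a=0$. Then $\CC$ is a line in $B(\Lambda,\varpi^{-1}\Lambda,0)=\BP^{n-1}$, on which $D=\Lambda\otimes\bO$. Put $\delta=\deg_\CC\Fil_1$, so that $\deg_\CC\Lie_0=q\delta$ by \eqref{bundles}. The divisor $\CZ(u)$ contains $\BP^{n-1}$ if $u\in\Lambda$, and misses it otherwise. The divisor $\CZ^*(y)$ contains a hyperplane, hence a line, if $y\in\Lambda^*$, and misses $\BP^{n-1}$ otherwise. All lines are rationally equivalent, so Lemma \ref{normal} gives
\[
\CZ(u)\cdot\CC=q\delta\,1_\Lambda(u),\qquad\CZ^*(y)\cdot\CC=-\delta\,1_{\Lambda^*}(y).
\]
The identity follows from $\vol_X(\Lambda)=q^{-1}$.

Suppose $a=1$. Then $\CC$ is a line in $B(\varpi\Lambda^\sharp,\Lambda^\sharp,n-1)=\BP^{n-1}$, on which $D^+=\Lambda^\sharp\otimes\bO$. Put $\delta=\deg_\CC\Lie_0$, so that $\deg_\CC\Fil_1=q\delta$. The same argument gives
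\[
\CZ(u)\cdot\CC=\delta\,1_{\Lambda^\sharp}(u),\qquad\CZ^*(y)\cdot\CC=-q\delta\,1_{(\Lambda^\sharp)^*}(y),
\]
and now $\vol_X(\Lambda^\sharp)=q$. The statement on $\CN$ follows from \eqref{volX}.
\end{proof}

\section{Horizontal curves}\label{s:hor}

\subsection{Multiplicities as integrals over the Tate module}
Let $K/\breve F$ be finite, and $X\in\CM(O_K)$. Put $T=T(X)$, and let $\Lambda$ be the lattice of the special fiber. For $y\in\BV^*$, let $G^*(y)\in[0,\infty]$ be the valuation of the ideal of $O_K$ cut out by $\CZ^*(y)$. It is the largest $r$ such that $y$ lifts modulo elements of valuation $\ge r$.

Fix a generator of $T_p\CE$. It identifies $T$ with $T_pX$, and the torsion of $\CE(O_C)$ with $F/O$. For $y\in\BV^*$ and $v\in V(X)$ define
\[
[y,v]=\lim_{N\to\infty}(\varpi^Ny)(\varpi^{-N}v\bmod T)\ \in\ \CE(O_C).
\]
This makes sense: modulo a given power of $\varpi$, the map $\varpi^Ny$ is a homomorphism for large $N$, and the value is then independent of $N$. The pairing is $O$-bilinear, Galois equivariant, and compatible with quasi-isogenies over $O_K$. If a multiple of $y$ lifts to $O_K$, then $[y,v]=y(v)\bmod O$.

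Put $r_0=1/(q^2-1)$. The nonzero points of the Lubin--Tate group $\CE[\varpi]$ have valuation $r_0$, and the other nonzero torsion points have smaller valuation. The logarithm is an isometric bijection on the ball $\val>r_0$. So a point $x\in\CE(O_C)$ satisfies $\val\log x>r_0$ if and only if $\val(x-a)>r_0$ for some torsion point $a$. This $a$ is unique, and $\val(x-a)=\val\log x$. For non-torsion $x$ put
\[
\kappa(x)=\psi_F(a)\,(\val\log x-r_0)\ \text{ in this case},\qquad\kappa(x)=0\ \text{ otherwise}.
\]
If $\mu>0$ and $N$ is large in terms of $\mu$, then
\begin{equation}\label{kappa}
\kappa(x)=\sum_{a\in\CE[\varpi^N]}\psi_F(a)\val(x-a)\qquad(\val x\ge\mu).
\end{equation}
Indeed, write $\val(x-a)=\int_0^\infty1_{\val(x-a)>r}\,dr$. For $r<r_0$ the set of $a$ with $\val(x-a)>r$ is stable under $\CE[\varpi]$, so it contributes $0$.

\begin{proposition}\label{disc}
\begin{enumerate}
\item There is a constant $c>0$ such that, for all $y\in\Lambda^*$ of which no nonzero multiple lifts to $O_K$,
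\[
\frac1{\vol(T)}\int_T\kappa([y,v])\,dv=G^*(y)+c .
\]
\item The bilinear form $\log[y,v]$ is a product of $F_0$-linear forms $l(y)h(v)$. Here $h\ne0$, and $l(y)\ne0$ for $y$ as in (1).
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: a closed disc of extensions.} For a scheme over $\Spf O_K$, consider the extensions of modules
\[
0\to\CE\to X'\to X\to0
\]
equipped with a quasi-homomorphism $\rho:X\to X'$ that splits them. They form a group $P$ under Baer sum. An element is $0$ if and only if $\rho$ is a homomorphism.

The splitting frames $X'$ by $\CE\times\BX$. In the corresponding Rapoport--Zink space, $P$ is defined by the closed condition that $\CE\to X'\to X$ are homomorphisms, and the open conditions that $\CE\times X\to X'$ has height $0$ and $\Lie\CE\to\Lie X'$ is fiberwise injective. So $P$ is a formal scheme, locally formally of finite type. By Grothendieck--Messing theory, the lifts along a square-zero ideal $\mathcal I$ form a torsor under $\Hom(\Fil_1X,\Lie_1\CE)\otimes\mathcal I$. So $P$ is formally smooth of relative dimension $1$.

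Each $y\in\BV^*$ gives a point $\epsilon(y)\in P(O_K)$, namely $\CE\times X$ with $\rho=(y,1)$. We claim that for $y\in\Lambda^*$ these points lie in the identity component $P^0$. Use Lemma \ref{points} for the special fiber of $X$. For $\theta\in k$, define $\omega_\theta:D^+\to\breve F/\bO$ by
\[
\omega_\theta(\Lambda)=0,\qquad\omega_\theta(\tau^jz)=\theta^{q^{2j}}/\varpi\quad(0\le j\le a).
\]
It commutes with $\tau$ on $D$. So the lattice $\{(\nu,w)\in\breve F\times D^+:\nu\equiv\omega_\theta(w)\}$, together with the preimage of $D$ in it, defines an extension. As $\theta$ varies we get a nonconstant map from the perfect affine line to $P$. Its image contains $0$. It contains the reduction of $\epsilon(y)$ for $y\in\Lambda^*$, because $\pm y|_{D^+}$ is of the form $\omega_\theta$ modulo $\bO$. This proves the claim.

It also shows that the group $P_{\rm red}$ has dimension $1$. Hence $P_{\rm red}=P\otimes k$, and $P^0\otimes k=\mathbb G_a$. Therefore $P^0=\Spf O_K\langle s\rangle$, with origin $s=0$. By construction
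\begin{equation}\label{coord}
\val s(\epsilon(y))=G^*(y)\qquad(y\in\Lambda^*).
\end{equation}

\emph{Step 2: characters of the disc.} For $v\in T$, the limit of $(\varpi^N\rho)(\varpi^{-N}v\bmod T)$ is a point of $X'$ that maps to $0$ in $X$. This defines a homomorphism $f_v:P^0\to\CE$ over $O_C$, given by a series $f_v\in O_C\langle s\rangle$. It is $O$-linear in $v$, and $f_v(\epsilon(y))=[y,v]$. We need two properties.

(a) \emph{A torsion point killed by all $f_v$ is $0$.} For such a point some $\varpi^N\rho$ is a homomorphism over $O_C$. It kills the generic fiber of $X[\varpi^N]$, hence $X[\varpi^N]$ itself. So $\rho$ is a homomorphism.

(b) \emph{Some $f_v$ is nonzero.} If a point of $P^0(O_K)$ is killed by all $f_v$, then the limits of $(\varpi^N\rho)(\varpi^{-N-j}v\bmod T)$, for $j\ge0$, give a Galois equivariant section of $T_pX'\to T_pX$. By Tate's theorem the extension splits, so the point is some $\epsilon(y)$. But the reductions of the $\epsilon(y)$ form the group $\BV^*/(\Lambda^\sharp)^*$, whose $p$-torsion is finite, whereas $P^0(k)=k$.

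Put $h(v)=f_v'(0)$. Invariant differentials on $P^0$ are proportional. So if $h(v)=0$ then $f_v=0$, and otherwise $f_v$ is \'etale on the generic fiber, with finite kernel. For the same reason $\log f_v$ is $h(v)$ times a function independent of $v$, whose zeros are the torsion points. For $y$ as in (1), the point $\epsilon(y)$ is not torsion. With (b), this proves (2).

\emph{Step 3: Weierstrass preparation.} Let $h(v)\ne0$, and let $\mu_v>0$ be the least valuation of a coefficient of $f_v$. Since $f_v(0)=0$ and $f_v-a$ has simple zeros,
\[
\val(f_v(s)-a)=\min(\mu_v,\val a)+\sum_{f_v(w)=a}\val(s-w).
\]
The points $w$ with $f_v(w)$ torsion form a finite group, which must be the torsion subgroup $P^0_{\rm tors}$. Multiply by $\psi_F(a)$ and sum over $a$. By \eqref{kappa} and the argument that proved it,
\[
\kappa(f_v(s))=(\mu_v-r_0)_++\sum_{w\in P^0_{\rm tors}}\psi_F(f_v(w))\val(s-w).
\]
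Now average over $v\in T$. For $w\ne0$, the map $v\mapsto f_v(w)\in F/O$ is $O$-linear and nonzero by (a), so its term disappears. What remains is $\val(s)+c$, where $c$ is the average of $(\mu_v-r_0)_+$. This is finite because $\mu_v\le\val h(v)$. It is positive because $\mu_v\to\infty$ as $v\to0$. Together with \eqref{coord} this proves (1).
\end{proof}

\subsection{Modules with complex multiplication}\label{ss:cm}
Let $A_{0,1}/F_0$ be a finite extension such that $A_1=A_{0,1}\otimes_{F_0}F$ is a field. Let $e_1$ be its ramification index, $q_1$ its residue cardinality and $\pi$ a uniformizer. Let $O_1$ be the ring of integers of $A_1$.

Fix an $F$-embedding $\varphi:A_1\to C$, and put $K=\breve F\varphi(A_1)$. Let $\chi_\varphi:\mathrm{Gal}(\bar K/K)\twoheadrightarrow O_1^\times$ be the Lubin--Tate character, and let $\chi=\chi_\varphi/\overline{\chi_\varphi}$. The character $\chi$ maps onto the norm one group $A_1^1$. It is crystalline, with weight $1$ at $\varphi$, weight $-1$ at $a\mapsto\varphi(\bar a)$, and weight $0$ elsewhere.

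By (P2) there is a module $X_\varphi$ over $O_K$ with $O_1$-action, such that $V_1=V(X_\varphi)$ is the $A_1$-line with Galois action $\chi$. Its signature is $(1,n_1-1)$, where $n_1=[A_1:F]$. Its special fiber has complex multiplication by a field, so it is isoclinic and isogenous to $\CE^{n_1}$. Let $\BV_1$ be the space of quasi-homomorphisms from $\CE$ to this fiber. By (P3), $X_\varphi$ has a quasi-polarization inducing the involution of $A_1$, unique up to $A_{0,1}^\times$. Fix one.

For $w$ in $V_1$ or $\BV_1$ put $\|w\|=\vol(O_1w)$. This is an integral power of $q_1$ if $w\ne0$, and $\|\pi w\|=q_1^{-2}\|w\|$. By \eqref{volX} and Lemma \ref{points}, $\vol(\Lambda)/\vol(T(X_\varphi))$ is an odd power of $q$. Hence
\begin{equation}\label{parity}
\text{the exponents of $q_1$ in $\|\cdot\|$ have opposite parities on $V_1$ and $\BV_1$.}
\end{equation}
So $V_1$ and $\BV_1$ are the two hermitian $A_1$-lines. Let $d^\times w=(1-q_1^{-2})^{-1}dw/\|w\|$, so that each $O_1^\times$-orbit in $V_1\smallsetminus0$ has volume $1$.

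Let $V'$ be any hermitian space, and consider $X_\varphi\times(V'\otimes\CE)$ up to isogeny. Its two hermitian spaces are $V=V_1\oplus V'$ and $\BV=\BV_1\oplus V'$. Each $O$-lattice $T\subset V$ gives a module $X_T$ in this isogeny class, defined over the fixed field $K_T$ of the stabilizer of $T$ in the Galois group. We have $X_T^\vee=X_{T^\vee}$.

Let $G_T(u)$ be the valuation of the ideal of $O_{K_T}$ cut out by $\CZ(u)$. For $u=u_1+u'\in\BV$ with $u_1\ne0$, put
\[
H_T(u)=\frac1{e_1}\int_{V_1}1_T(w+u')\min\Bigl(1,\frac{\|w\|}{\|u_1\|}\Bigr)d^\times w .
\]
Until the end of this section, all functions are evaluated where $u_1\ne0$. Let $\Lambda_T\subsetneq\Lambda_T^\sharp$ be the lattices of the special fiber of $X_T$. Then $\Lambda_T^\sharp=\Lambda_{T^\vee}^\vee$, and $G_T>0$ exactly on $\Lambda_T$.

\begin{proposition}\label{GH}
There is $c_T>0$ such that $H_T=G_T+c_T$ on $\Lambda_T^\sharp$.
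\end{proposition}

\begin{proof}
\emph{Step 1: the formula up to one constant.} Let $H_T^\vartheta$ be defined like $H_T$, with $\vartheta\|w\|$ in place of $\|w\|$. We first prove the proposition for $H_T^\vartheta$, with some $\vartheta>0$ independent of $V'$ and $T$.

Apply Proposition \ref{disc}(2) to $X_\varphi$. Since $[ya,v]=[y,av]$ for $a\in A_1$, the form $h$ is an eigenvector of $A_1$, and so is $l$. Hence multiplying $y$ or $v$ by $a$ adds $\val(a)$ to $\val\log[y,v]$.

Suppose $\val\log[y,v]>r_0$, and let $a$ be the nearest torsion point. Choose a Galois element with $\chi=-1$, acting on $T_p\CE$ by the unit $\nu$. It multiplies $[y,v]$ by $-\nu$ and $a$ by $\nu$. Since $p$ is odd, $a=0$.

It follows that for $v=v_1+v'\in V$,
\[
\kappa([u^*,v])=\frac1{e_1}\Bigl(\beta\,1_M+\sum_{j\ge1}1_{\pi^jM}\Bigr)(v_1)\ \psi_F((v',u')).
\]
Here $0<\beta\le1$ is a constant, and $M=\{v_1:\val\log[u_1^*,v_1]>r_0\}$ is an $O_1$-lattice. The ratio $\vol(M^\vee)/\|u_1\|$ is constant. For any lattice $M\subset V_1$, Fourier inversion gives
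\begin{equation}\label{inv}
\frac1{\vol(T^\vee)}\int_{T^\vee}1_M(v_1)\psi_F((v',u'))\,dv=\vol(M)\int_{M^\vee}1_T(w+u')\,dw .
\end{equation}
Summing a geometric series, with $\beta'=\beta+(1-\beta)q_1^{-2}\in(q_1^{-2},1]$, we find
\[
\beta\vol(M)1_{M^\vee}(w)+\sum_{j\ge1}\vol(\pi^jM)1_{\pi^{-j}M^\vee}(w)=\frac1{1-q_1^{-2}}\min\Bigl(\frac1{\|w\|},\frac{\beta'}{\vol(M^\vee)}\Bigr).
\]
So the average of $\kappa([u^*,v])$ over $T^\vee$ is $H_T^\vartheta(u)$, where $\vartheta=\beta'\|u_1\|/\vol(M^\vee)$. For the module $X_{T^\vee}$ we have $G^*(u^*)=G_T(u)$ by duality. Proposition \ref{disc}(1) for this module gives
\begin{equation}\label{GHt}
H_T^\vartheta=G_T+c_T\quad\text{on }\Lambda_{T^\vee}^\vee=\Lambda^\sharp_T .
\end{equation}

\emph{Step 2: $\vartheta=1$.} We use the integrality of a single multiplicity. Rescaling the polarization changes neither $\beta$ nor the lattice $M^\vee$, and it scales both measures equally. So it does not change $\vartheta$, and we may assume that $V_1$ has a self-dual $O_1$-lattice $M_0$. Let $V'$ be $V_1$ with the opposite form, and take the self-dual lattice
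\[
T=\{(w,w')\in\pi^{-1}M_0\oplus\pi^{-1}M_0:\ w-w'\in\pi M_0\}.
\]
Its stabilizer in $A_1^1$ consists of the elements congruent to $1$ modulo $\pi^2$. So $[K_T:\breve F]=e_1q_1(q_1+1)$.

The lattice $\Lambda_T$ is stable under the diagonal action of $O_1$. It is also stable under $(-1,1)$: the lattice $(-1,1)T$ is a Galois conjugate of $T$, and Galois conjugation does not change the framed special fiber. So $\Lambda_T=\Lambda_1\oplus\Lambda'$ is a sum of integral $O_1$-lattices.

By \eqref{GHt}, $H_T^\vartheta$ is constant on $\Lambda_T^\vee\smallsetminus\Lambda_T$. This determines both summands.
\begin{itemize}
\item On $\BV_1$, the function $H_T^\vartheta$ is strictly decreasing in $\|u_1\|$. Also $\Lambda_1\ne\Lambda_1^\vee$ by \eqref{parity}. So $\Lambda_1^\vee=\pi^{-1}\Lambda_1$. Evaluating at a generator of $\Lambda_1^\vee$, where $\|u_1\|=q_1$, gives
\[
e_1c_T=\sum_{j\ge1}\min(1,\vartheta q_1^{-2j-1}).
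\]
\item Let $u_1$ be very small. Then $e_1H_T^\vartheta(u_1+u')$ is $(q_1^2-1)^{-1}$ if $u'$ generates $M_0$, and $q_1^{-2}(q_1^2-1)^{-1}$ if $u'$ generates $\pi^{-1}M_0$. These values differ, so $\Lambda'=M_0$.
\end{itemize}
Take $u_1$ very small and $u'$ generating $M_0$. Then $G_T(u)>0$, so $e_1c_T<(q_1^2-1)^{-1}$, and no term of the sum equals $1$. Thus $e_1c_T=\vartheta q_1^{-1}(q_1^2-1)^{-1}$, and
\[
[K_T:\breve F]\,G_T(u)=q_1(q_1+1)\,\frac{1-\vartheta/q_1}{q_1^2-1}=\frac{q_1-\vartheta}{q_1-1}.
\]
The left side is a length, hence a positive integer. The right side is less than $2$. So $\vartheta=1$.
\end{proof}

\subsection{The Fourier transform}

\begin{theorem}\label{horizontal}
For every lattice $T\subset V$ we have $G_T=(H_T-c_T)_+$. This function is a convergent series of positive multiples of characteristic functions of lattices, and
\[
G_{T^\vee}+\vol(T)^{-1}\wh{G_T}=H_{T^\vee}.
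\]
\end{theorem}

\begin{proof}
Let $M_j\subset V_1$ and $M_j'\subset\BV_1$ be the balls $\|\cdot\|\le q_1^{-j}$. By \eqref{parity}, their duals are $M_{-j-1}$ and $M'_{-j-1}$, and $\vol(M_j)\vol(M_j')=q_1^{-2j-1}$. Expanding $1/\max(\|w\|,\|u_1\|)$ as a geometric series gives
\[
H_T=\sum_{j\in\BZ}h_{j,T},\qquad h_{j,T}(u)=\frac{q_1^{j+1}}{e_1(q_1+1)}\,1_{M_j'}(u_1)\int_{M_j}1_T(w+u')\,dw .
\]
Each $h_{j,T}$ is a positive multiple of the characteristic function of a lattice $\Lambda(j,T)$, and these lattices decrease as $j$ grows. By \eqref{inv}, with $T$ and $T^\vee$ exchanged,
\begin{equation}\label{hdual}
\wh{h_{j,T}}=\vol(T)\,h_{-j-1,T^\vee},\qquad\text{so}\qquad\Lambda(j,T)^\vee=\Lambda(-j-1,T^\vee).
\end{equation}

By Proposition \ref{GH}, $H_T=c_T>0$ on the nonempty set $\Lambda_T^\sharp\smallsetminus\Lambda_T$, and $H_T>c_T$ on $\Lambda_T$. So for some integer $j_0$,
\[
\Lambda_T^\sharp\subseteq\Lambda(j_0,T),\qquad\Lambda_T^\sharp\cap\Lambda(j_0+1,T)=\Lambda_T .
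\]
The same holds for $T^\vee$, with an integer that we write as $-j_1-2$. Taking duals, it reads
\[
\Lambda(j_1+1,T)\subseteq\Lambda_T,\qquad\Lambda_T+\Lambda(j_1,T)=\Lambda_T^\sharp .
\]
The two inclusions give $j_0\le j_1$. The two equalities give $j_1\le j_0$. Hence $\Lambda_T^\sharp=\Lambda(j_0,T)$ and $\Lambda_T=\Lambda(j_0+1,T)$. It follows that
\[
G_T=(H_T-c_T)_+=\sum_{j>j_0}h_{j,T},\qquad G_{T^\vee}=\sum_{j>-j_0-2}h_{j,T^\vee}.
\]
By \eqref{hdual}, $\vol(T)^{-1}\wh{G_T}$ is the sum of the remaining terms of $H_{T^\vee}$.
\end{proof}

\part{The proof of the arithmetic transfer identities}

\section{The functional equation on the geometric side}

Let $g\in\U(\BV)$ have distinct eigenvalues, and keep the notation of \S\ref{s:an}. Put $\CF=\Gamma_g\cap\Delta$, the intersection being taken in $\CR$. Let $\Sigma\subset A^1$ be a discrete, torsion-free, cocompact subgroup. Normalize the measure so that $A^1/\Sigma$ has volume $1$.

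Call an index $i$ \emph{inert} if $A_i=A_{0,i}\otimes F$ is a field. For inert $i$ write $\BV=\BV_i\oplus V'$, where $\BV_i=A_i\BV$. Let $V^{(i)}=V_i\oplus V'$, where $V_i$ is the other hermitian $A_i$-line.

\begin{lemma}\label{generic}
The generic fibers of $\Gamma_g$ and $\Delta$ meet transversally. Their geometric intersection points are the modules $X_T$ of \S\ref{ss:cm}, indexed by an inert $i$, an $F$-embedding $\varphi:A_i\to C$, and a $g$-stable vertex lattice $T\subset V^{(i)}$ of type $t$.
\end{lemma}

\begin{proof}
The period map to $\BP^{n-1}$ is \'etale and equivariant. Since $g$ has distinct eigenvalues, its fixed points on $\BP^{n-1}$ are nondegenerate. This gives transversality.

For given $(i,\varphi)$, choose an $A_i$-linear identification of the space of special quasi-homomorphisms of $X_\varphi$ with $\BV_i$. Scale the polarization so that it is an isometry. This frames $X_\varphi\times(V'\otimes\CE)$, and the modules $X_T$ listed are distinct fixed points.

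Conversely, let $X$ be a fixed point over a large finite extension of $\breve F$. The algebra $A$ acts faithfully on $V(X)$, so $V(X)$ is free of rank $1$. By the signature condition, its only nonzero weights are $1$ at some $F$-linear $\varphi:A\to C$ and $-1$ at some conjugate-linear $\varphi'$. The Galois action is unitary, so $\varphi'(a)=\varphi(\bar a)$.

Each field factor of $A$ cuts out an isogeny factor of $X$. Its special fiber is isogenous to a power of $\CE$, so its weights have sum $0$. Hence $\varphi$ and $\varphi'$ factor through the same field, which is therefore an inert $A_i$. By (P2), $X$ is $A$-linearly isogenous to $X_\varphi\times(V'\otimes\CE)$. After composing with an element of $A^\times$, the quasi-isogeny respects the framings, and hence the polarizations. So $X=X_T$ with $T$ as stated.
\end{proof}

\begin{lemma}\label{cycle}
After shrinking $\Sigma$, there is a $1$-cycle $\CC$ on $\CN_{\rm red}$, with proper support and rational coefficients, such that on the class of $(\BV,g)$
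\[
I_\CZ=\Bigl(\CZ(\cdot)\cdot\CC+\sum G_T\Bigr)^\natural,\qquad I_\CY=\Bigl(\CY(\cdot)\cdot\CC+\sum G_{T^\vee}\Bigr)^\natural .
\]
The sums are over the finitely many $(i,\varphi,T)$ of Lemma \ref{generic} modulo $\Sigma$.
\end{lemma}

\begin{proof}
At a point of $\CF(k)$ the lattice $\Lambda$ is $g$-stable. The polarization gives $\Lambda\subseteq(\Lambda^\sharp)^\vee\subseteq\varpi^{-1}\Lambda$, so $\Lambda\subseteq\Lambda^\vee\subseteq\varpi^{-2}\Lambda$ by Lemma \ref{points}. Such lattices are finite in number modulo $\Sigma$, and only finitely many contain a given cyclic vector. The points with a given $\Lambda$ lie in a projective variety. So, after shrinking $\Sigma$, the map $\CF\to\CF/\Sigma$ is a local isomorphism, injective on each irreducible component, and $\CF_{\rm red}/\Sigma$ is proper.

Next, $\CF$ is $\varpi$-adic. Otherwise some $\Spf k[[s]]\to\CF$ would not factor through $\CN_{\rm red}$. Up to isogeny, the corresponding module is a product of factors with complex multiplication by a field. Their fibers are isoclinic, of the slope of $\CE$. By (P4) the framing is then a quasi-isogeny over $\mathrm{Spec}\,k[[s]]$. So the map does factor through $\CN_{\rm red}$.

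Thus $\CF/\Sigma$ is the union of a thickening of $\CF_{\rm red}/\Sigma$ and finitely many horizontal curves. For cyclic $u$, the divisors $\CZ(u)$ and $\CY(u)$ contain none of the horizontal curves, so they meet $\CF$ in proper schemes. Pulling back to $\CF$ and intersecting with them therefore gives linear forms on $K_0'(\CF/\Sigma)_\BQ$. These vanish on the classes of closed points.

It remains to see that the class of $\CO_{\Gamma_g}\otimes^\BL\CO_\Delta$ is a combination of curves and points. Let $\mathcal I$ be the ideal of $\CF$ in $\Gamma_g$. Then $\mathcal G=\bigoplus\mathcal I^j/\mathcal I^{j+1}$ is a coherent sheaf of dimension at most $n$ on the normal bundle of $\Delta$ restricted to $\CF$. This bundle has rank $n-1$. By deformation to the normal cone, our class is the derived restriction of $\mathcal G$ to the zero section. (This is valid on formal schemes: the Tor sheaves of the extended Rees algebra of $\mathcal I$ against $\CO_\Delta[z]$ are finitely generated graded $\CO_\CF[z]$-modules, so their derived fibers at $z=0$ and $z=1$ have the same class.)

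The $\varpi$-power torsion of $\mathcal G$ has a finite filtration by sheaves on the bundle over the $k$-scheme $\CF_{\rm red}/\Sigma$. By Riemann--Roch \cite[Theorem 18.3]{Ful}, it contributes cycles of dimension at most $n-(n-1)=1$. The torsion-free quotient contributes a class supported on the horizontal curves. By Lemma \ref{generic}, each of these has multiplicity $1$.

Lift the vertical curves to a cycle $\CC$ on $\CF$. A horizontal curve meets $\CZ(u)$ with multiplicity $\sum G_T(u)$, and $\CY(u)$ with multiplicity $\sum G_{T^\vee}(u)$, the sums being over its geometric points. So $I_?$ is the sum of the $\Sigma$-translates of the function in parentheses. As $I_?$ is $A^1$-invariant, averaging over $A^1/\Sigma$ gives the lemma.
\end{proof}

\begin{proposition}\label{geometric}
The functions $I_\CZ,I_\CY$ are locally constant on $A_0^\times$ and lie in $L^2(A_0)$. On the odd classes,
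\[
I_\CY=(-q)^t\sW I_\CZ+\sK .
\]
\end{proposition}

\begin{proof}
Each odd class is the class of some $(\BV,g)$, and we work on it. By Theorems \ref{vertical} and \ref{horizontal}, the functions in Lemma \ref{cycle} have bounded support, are locally constant on cyclic vectors, and have at most logarithmic growth. This gives the first claim.

Lemma \ref{weil} extends to $G_T$ by monotone convergence, since $G_T$ is a positive series of characteristic functions of lattices. We have $\eta(\det\BV)=-(-1)^t$ and $\vol(T)=q^{-t}$. So the two theorems give
\[
I_\CY-(-q)^t\sW I_\CZ=\sum_{i,\varphi,T}H_{T^\vee}(u),
\]
where the sum is now over \emph{all} triples of Lemma \ref{generic}. There are $e_if_i$ embeddings $\varphi$, where $e_i$ is the ramification index. Summing over $T$ inside the integral, the right side becomes
\[
\sum_{i\text{ inert}}f_i\int_{V_i}U_\CY(V^{(i)},g,w+u')\min\Bigl(1,\frac{\|w\|}{\|u_i\|}\Bigr)d^\times w .
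\]

The invariant of $w+u'$ is obtained from $\xi$ by replacing $\xi_i$ by an element $\xi_i'$ whose order has the opposite parity. The measure $d^\times w$ pushes forward to $d^\times\xi_i'$, and $\|w\|/\|u_i\|=|\xi_i'|/|\xi_i|$ for the normalized absolute value of $A_{0,i}$. Put $z=\xi_i'-\xi_i$. Then $|z|=\max(|\xi_i|,|\xi_i'|)$, so
\[
\min(1,|\xi_i'|/|\xi_i|)\,d^\times\xi_i'=d^\times z .
\]
For all other $z$, and for all $z$ when $i$ is not inert, $\xi+z$ is odd or singular and contributes nothing to \eqref{K}. So the right side is $\sK(\xi)$.
\end{proof}

\section{Conclusion by induction}

\begin{proof}[Proof of Theorem \ref{main2}]
We induct on the rank $n$, for all $t$ at once. Rank $0$ is trivial. Assume the theorem in rank $n-1$.

\emph{Boundary cases.} The $\CZ$-identities hold if $\val(u,u)\le0$. Indeed, all terms vanish unless $(u,u)$ is a unit and $(gu,u)\in O$. In that case we scale $u$ to have norm $1$, and apply Lemma \ref{twist}, Proposition \ref{cayley} and the induction hypothesis. By \eqref{dual}, the $\CY$-identities hold if $\val(u,u)\le-1$.

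\emph{Separable data.} Fix a separable characteristic polynomial. First put $\Phi_?=S_?(\cdot,0)-U_?$. By Proposition \ref{analytic}(1),
\begin{equation}\label{hom}
\Phi_\CY=(-q)^t\sW\Phi_\CZ .
\end{equation}
By the boundary cases, $\Phi_\CZ$ is supported on $\val\tr\xi\ge1$ and $\Phi_\CY$ on $\val\tr\xi\ge0$. By Lemma \ref{unc} both vanish almost everywhere. Being locally constant, they vanish on $A_0^\times$.

Now put $\Phi_?=J_?-I_?$ on the odd classes, and $\Phi_?=0$ on the even ones. The term $\sK$ is the same in Propositions \ref{analytic}(2) and \ref{geometric}, and $\sW$ commutes with restriction to the odd classes. So \eqref{hom} holds again, and the same argument gives $\Phi_?=0$.

\emph{All data.} By \eqref{dual} it suffices to prove the $\CZ$-identities, and we may assume that $(u,u)$ is integral. By Proposition \ref{cayley}, our datum is $(V,g,e)^\flat$ for some datum of rank $n+1$. Choose $\zeta$ as in Lemma \ref{twist}. The three $\CZ$-functions take the same values at
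\[
(V,g,e)^\flat,\qquad(V,g,e),\qquad(V,\zeta g,e),\qquad(V,\zeta g,e)^\flat .
\]
The last datum is separable of rank $n$, so the identities hold for it. This proves Theorem \ref{main2}, and with it Theorem \ref{main}.
\end{proof}

\end{document}
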